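\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\def\RR{\mathbb R}
\def\esp{\mathbf E}
\def\prob{\mathbf P}
\def\op{{\rm op}}
\def\tr{{\rm tr}\,}
\def\cI{\mathcal I}
\def\cJ{\mathcal J}
\def\cP{\mathcal P}
\def\cW{\mathcal W}
\def\cG{\mathcal G}
\def\AA{\mathbb A}
\def\nn{\mathfrak n}

\begin{document}

\title{\bf Estimation of $U$-statistic functionals with Gaussian deviations under finite variance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study estimation of $\esp h(X_1,\dots,X_m)$ from $n$ independent observations when the kernel $h$ is only known to have finite variance. For every order $m$, we construct an estimator whose deviations obey Lata{\l}a's bound for the corresponding Gaussian chaos, and we show that this bound cannot be improved. For $m=2$ it is attained in polynomial time. In particular, two moments suffice to estimate and test the norm of a mean vector at the Gaussian minimax rate, for every covariance and for error probabilities down to $e^{-cn}$.
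\end{abstract}

\section{Introduction}

Let $X_1,\dots,X_n$ be i.i.d.\ with unknown law $P$ on a measurable space $\mathcal X$. Given a measurable kernel $h:\mathcal X^m\to\RR$, we want to estimate
$$
\theta=\int h\,dP^m ,
$$
assuming only that $\int h^2\,dP^m<\infty$. Such functionals include polynomials of a mean vector, kernel distances between distributions and the signal strength in linear regression.

Write $[m]=\{1,\dots,m\}$ and consider the Hoeffding decomposition $h=\theta+\sum_{\emptyset\ne A\subseteq[m]}h_A$. The component $h_A$ depends only on $x_A=(x_j)_{j\in A}$ and integrates to zero in each of these variables. Let $\cP(A)$ be the set of partitions of $A$ into nonempty cells. For a square integrable function $g$ of $x_A$ and $\cI\in\cP(A)$, put
$$
\|g\|_{\cI}=\sup\Big\{\int g\prod_{B\in\cI}u_B(x_B):\ \|u_B\|_{2}\le1\ \text{for all }B\in\cI\Big\},
$$
where integrals and norms refer to the product measure. The partition with one cell gives $\|g\|_2$, and finer partitions give smaller norms. For $k\ge1$, define
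\begin{equation}\label{phi}
\phi_k=\sum_{\emptyset\ne A\subseteq[m]}\ \sum_{\cI\in\cP(A)}\frac{k^{|\cI|/2}}{n^{|A|/2}}\,\|h_A\|_{\cI}.
\end{equation}
This is the Gaussian benchmark for our problem. Expand each $h_A$ in a product basis, and replace the empirical means of the basis functions, separately in each argument, by independent $\mathcal N(0,1/n)$ variables. By Lata{\l}a's theorem \cite{Lat,AW}, the $L_k$-norm of the resulting Gaussian polynomial is of order $\phi_k$ for $k\ge2$.

\medskip

{\bf Estimation of $\theta$.} We look for an estimator $\hat\theta$, depending only on $h,n,k$, such that
\begin{equation}\label{goal}
\prob\big(|\hat\theta-\theta|>C_m\phi_k\big)\le e^{-k}\qquad\text{for every $P$ with }h\in L_2(P^m),
\end{equation}
where $C_m$ depends only on $m$. For $m=1$ this is the classical problem of sub-Gaussian mean estimation. To our knowledge, it has been open for every $m\ge2$.

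\medskip

{\bf Estimation of $\|\mu\|$ and signal detection.} Let $X_1$ take values in a separable Hilbert space and have mean $\mu$ and covariance $\Sigma$. The kernel $\langle x_1,x_2\rangle$ gives $\theta=\|\mu\|^2$. We ask whether $\|\mu\|$ can be estimated, and the hypothesis $\mu=0$ tested, with error probability $e^{-k}$ at the rate
\begin{equation}\label{rk}
r_k=\Big(\frac{\sqrt k\,\|\Sigma\|_F+k\,\|\Sigma\|_\op}{n}\Big)^{1/2}
\end{equation}
that is optimal for Gaussian observations.

\section{Related work}

\paragraph{Means and $U$-statistics.}
For $m=1$, the bound \eqref{goal} is attained by the median of means, and not by the sample mean \cite{Cat,DLLO}. For $m\ge2$, the partition norms appear in the inequalities of Gin\'e, Lata{\l}a and Zinn \cite{GLZ} and Adamczak \cite{Ada} for ordinary $U$-statistics. These inequalities contain further terms that require boundedness or high moments.

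The closest result under finite variance is due to Joly and Lugosi \cite{JL}. For a symmetric kernel whose components of orders $1,\dots,q-1$ vanish, their estimator has error
\begin{equation}\label{JL}
C_m\|h-\theta\|_2\,(k/n)^{q/2}.
\end{equation}
For $k\le n$, the rate $\phi_k$ is never of larger order than \eqref{JL}, and it can be smaller by a factor $k^{(m-1)/2}$. For instance, let $X_1\in\RR^d$ be centered with identity covariance, and let $h=\sum_{i\le d}x_{1,i}\cdots x_{m,i}$. Then \eqref{JL} is of order $\sqrt d\,(k/n)^{m/2}$, whereas $\phi_k\asymp(\sqrt{dk}+k^{m/2})\,n^{-m/2}$. Minsker and Wei \cite{MW} treat matrix-valued kernels at the nondegenerate rate $\sqrt{k/n}$.

\paragraph{The norm of a mean.}
Lugosi and Mendelson \cite{LM} showed that, under two moments, $\mu$ itself can be estimated with error of order $\{(\tr\Sigma+k\|\Sigma\|_\op)/n\}^{1/2}$. Efficient algorithms followed \cite{Hop,DL,DKP}. The norm inherits this rate by plug-in. A median of $U$-statistics gives instead $(k\|\Sigma\|_F/n)^{1/2}$. For identity covariance in $\RR^d$, the better of these two rates is
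$$
n^{-1/2}\min\big(\sqrt{d+k},\ d^{1/4}\sqrt k\big),\qquad\text{while}\qquad r_k\asymp n^{-1/2}\big((dk)^{1/4}+\sqrt k\big).
$$
At $k=\sqrt d$ the gap is a factor $d^{1/8}$. Nonasymptotic tests for Gaussian or bounded observations are studied in \cite{Bar,BF}. Sharp dependence on the confidence level is also known in particular discrete problems \cite{DGPP}.

In regression, the signal strength has been estimated by $U$-statistics in \cite{VG,KV,CCCTW}. Under moment conditions, the bounds of \cite{KV,CCCTW} are polynomial in the inverse error probability. Carpentier, Collier, Comminges, Tsybakov and Wang \cite{CCCTW} obtain the Gaussian dependence on $k$, for $k\le n^{1/3}$, when the design and the noise are sub-Gaussian.

\paragraph{Techniques.}
Our conditioning step resembles the one in \cite{CCCTW}. That paper freezes one subsample, evaluates a statistic without diagonal terms on another, and bounds its conditional variance by a quantity computed from the frozen part. It then uses partition norms \cite{AW} to reach high confidence. We condition successively over $m$ subsamples, and use trimming rather than an assumption on the tails.

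Uniformity over directions comes from Gaussian smoothing, as in Catoni and Giulini \cite{CG}. Aden-Ali \cite{AA} used such smoothing to reprove Lata{\l}a's theorem. For $m=2$, we borrow the rounding and minimax argument of \cite{DL,DKP}, and an eigenvector filter similar to that of \cite{AJKSZ}. The new ingredient is the self-consistent trimming of Section~\ref{sec:generic}, together with the recursion that analyzes it.

\section{Summary of the results}

Below, $k$ is any integer with $1\le k\le c_mn$.
\begin{itemize}
\item {\bf Kernels of any order.} One estimator satisfies \eqref{goal} for all $P$ (Theorem~\ref{th:main}). It needs no information on the norms in \eqref{phi} or on the degeneracy of $h$, and it tolerates $k$ arbitrary outliers.
\item {\bf Kernels of order two.} The same guarantee holds for a polynomial-time estimator (Theorem~\ref{th:two}). This gives the rate $r_k$ for estimating $\|\mu\|$ and for signal detection, with a consequence for heavy-tailed regression.
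\item {\bf Lower bounds.} In Gaussian models, $\phi_k$ is unimprovable for each multi-affine kernel and around each parameter value (Theorem~\ref{th:low1}), and $r_k$ is unimprovable for each $\Sigma$ (Theorem~\ref{th:low2}).
\end{itemize}
For $m\ge3$ we do not give an efficient algorithm. We do not optimize the constants, and we do not claim optimality in the number of outliers.

\section{Assumptions and notation}

The following condition is used in all the upper bounds.
\begin{itemize}
\item[$(H)$] The observations are i.i.d.\ with law $P$, and $h\in L_2(P^m)$.
\end{itemize}
The kernel need not be symmetric. A \emph{$k$-corruption} of the sample is any sample obtained by changing at most $k$ observations. The changes may depend on all the data.

The operator and Hilbert--Schmidt norms are $\|\cdot\|_\op$ and $\|\cdot\|_F$. Partition norms of tensors are defined as above, with counting measure. We write $\#$ or $|\cdot|$ for cardinality, and $x_+=\max(x,0)$. Unless stated otherwise, $c,C,C'$ are positive constants that depend only on $m$ and may change from line to line.

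\section{Generic estimator}\label{sec:generic}

Take integers $k_1,\dots,k_m,\ell\ge1$ with $\ell\sum_jk_j\le n$. Choose disjoint groups of indices $T_{j,b}$, for $j\in[m]$ and $b\in[k_j]$, each of size $\ell$. The data are summarized by the array
\begin{equation}\label{array}
M_{b_1\dots b_m}=\ell^{-m}\sum_{i_1\in T_{1,b_1}}\cdots\sum_{i_m\in T_{m,b_m}}h(X_{i_1},\dots,X_{i_m}).
\end{equation}
The groups $Z_{j,b}=(X_i)_{i\in T_{j,b}}$ are independent with law $\nu=P^\ell$. We can write
$$
M_{b_1\dots b_m}-\theta=H(Z_{1,b_1},\dots,Z_{m,b_m})
$$
with $H\in L_2(\nu^m)$. The size of $H$ will be measured by
\begin{equation}\label{N}
N=N_k(H)=\max_{\cI\in\cP([m])}k^{(|\cI|-m)/2}\|H\|_{\cI}.
\end{equation}

We give weights to the groups. Let $\cW$ be the convex compact set of all $w=(w_{j,b})$ with entries in $[0,1]$ and $\sum_bw_{j,b}\ge k_j/2$ for each $j$. Set
$$
\bar w_{j,b}=\frac{w_{j,b}}{\sum_{b'}w_{j,b'}},\qquad M(w)=\sum_{b_1,\dots,b_m}M_{b_1\dots b_m}\prod_{j=1}^m\bar w_{j,b_j}.
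$$
Which groups are harmful in one argument of the kernel depends on the weights used in the other arguments. We therefore let the trimming depend on $w$.

A \emph{trimming rule} is a continuous map $F=(F_{j,b})$ on $\cW$, with entries in $[0,1]$, such that $\sum_bF_{j,b}(w)\le k_j/4$ for all $j$ and $w$. We say that $w$ \emph{obeys} $F$ if $w_{j,b}\le1-F_{j,b}(w)$ for all $j,b$. Our estimator is
\begin{equation}\label{est}
\hat\theta=\inf_F\ \sup\big\{M(w):\ w\in\cW\text{ obeys }F\big\},
\end{equation}
where the infimum runs over all trimming rules.

\begin{lemma}\label{lem:fix}
For any two trimming rules, some $w\in\cW$ obeys both. If there is a rule $F^*$ such that $|M(w)-q|\le\rho$ for all $w$ obeying $F^*$, then $|\hat\theta-q|\le\rho$.
\end{lemma}
\begin{proof}
The map $w\mapsto1-\max(F(w),F'(w))$, taken entrywise, is continuous from $\cW$ to itself. By Brouwer's theorem it has a fixed point, which obeys both $F$ and $F'$. The choice $F=F^*$ in \eqref{est} gives $\hat\theta\le q+\rho$. For any $F$, a point obeying both $F$ and $F^*$ shows that the supremum in \eqref{est} is at least $q-\rho$.
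\end{proof}

In particular, $\hat\theta$ is finite. It is a 1-Lipschitz function of $M$ in the supremum norm, hence measurable. By Lemma~\ref{lem:fix}, it is enough to show that a good rule exists. That rule may depend on $P$, since the estimator does not have to identify it.

\begin{proposition}\label{prop:core}
Let Condition $(H)$ hold. There is an integer $\kappa\ge8$, depending only on $m$, such that the following is true for $k_j=\kappa^jk$. With probability at least $1-e^{-k}$, there is a trimming rule $F$ with $\sum_bF_{j,b}(w)\le k_j/8$ for all $j,w$, and such that $|M(w)-\theta|\le CN$ for every $w$ obeying $F$.
\end{proposition}

\section{Upper bounds for kernels of arbitrary order}\label{sec:any}

Let $\hat\theta$ be the estimator \eqref{est} with $k_j=\kappa^jk$ and $\ell=\lfloor n/(m\kappa^mk)\rfloor$.

\begin{theorem}\label{th:main}
Let Condition $(H)$ hold and let $1\le k\le n/(m\kappa^m)$. With probability at least $1-e^{-k}$,
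$$
|\hat\theta-\theta|\le C\sum_{\emptyset\ne A\subseteq[m]}\ \sum_{\cI\in\cP(A)}\frac{k^{|\cI|/2}}{n^{|A|/2}}\,\|h_A\|_{\cI}.
$$
On the same event, this bound holds when $\hat\theta$ is computed from any $k$-corruption of the sample.
\end{theorem}

For polynomials of a mean vector, the guarantee depends on $P$ only through its first two moments.

\begin{corollary}\label{cor:poly}
Let $f$ be a polynomial of degree at most $m$ on $\RR^d$, and let $k$ be as in Theorem~\ref{th:main}. There is an estimator $\hat f$ such that, for every $P$ with mean $\mu$ and covariance $\Sigma$, with probability at least $1-e^{-k}$,
$$
|\hat f-f(\mu)|\le C\sum_{r=1}^m\sum_{\cI\in\cP([r])}\frac{k^{|\cI|/2}}{n^{r/2}}\,\big\|D^rf(\mu)[\Sigma^{1/2}\,\cdot\,,\dots,\Sigma^{1/2}\,\cdot\,]\big\|_{\cI}.
$$
\end{corollary}

\section{Upper bounds for kernels of order two}\label{sec:two}

\subsection{A polynomial-time estimator}

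Let $m=2$. Form the matrix \eqref{array} with $k_1=k_2=K=\kappa'k$ and $\ell=\lfloor n/(2K)\rfloor$, where $\kappa'$ is a large enough absolute integer constant. For $q\in\RR$ and $w\in[0,1]^{2K}$, put
$$
\AA(q)=\begin{pmatrix}0&M-q\mathbf 1\mathbf 1^T\\ M^T-q\mathbf 1\mathbf 1^T&0\end{pmatrix},\qquad
\AA_w(q)={\rm diag}(w)^{1/2}\,\AA(q)\,{\rm diag}(w)^{1/2}.
$$
For a given $q$, start from $w=\mathbf 1$ and repeat the following step while $\AA_w(q)\ne0$. Take a unit eigenvector $v$ of $\AA_w(q)$ for an eigenvalue of largest modulus, and update
$$
w_i\leftarrow w_i-\eta v_i^2,\qquad \eta=\min_{i:v_i\ne0}w_i/v_i^2 .
$$
Since $v_i=0$ whenever $w_i=0$, each step sets a new weight to zero. So there are at most $2K$ steps.

Let $R(q)$ be the smallest value of $\|\AA_w(q)\|_\op$ among the iterates, including the initial one, for which $\sum_i(1-w_i)\le K/4$. Define $\tilde\theta$ as a minimizer of $R$ over the finite set
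$$
\mathcal Q=\Big\{M_{ab}+\frac iK(M_{a'b'}-M_{ab}):\ a,b,a',b'\in[K],\ 0\le i\le K\Big\}.
$$
Forming $M$ takes at most $n^2$ evaluations of $h$. The rest takes a number of arithmetic operations and $2K\times2K$ eigendecompositions that is polynomial in $k$.

\begin{theorem}\label{th:two}
Let $m=2$, let Condition $(H)$ hold and let $1\le k\le n/(2\kappa')$. With probability at least $1-e^{-k}$, we have $|\tilde\theta-\theta|\le C\phi_k$ for the sample and for all its $k$-corruptions.
\end{theorem}

\subsection{Estimation of $\|\mu\|^2$ and $\|\mu\|$, and signal detection}

Let $\hat Q$ be the estimator $\tilde\theta$ for the kernel $\langle x_1,x_2\rangle$, and set $\hat\Lambda=(\hat Q_+)^{1/2}$.

\begin{corollary}\label{cor:norm}
Let $\esp\|X_1\|^2<\infty$ and $1\le k\le n/(2\kappa')$. With probability at least $1-e^{-k}$,
$$
\big|\hat Q-\|\mu\|^2\big|\le C\Big(\sqrt{\frac{k\langle\mu,\Sigma\mu\rangle}{n}}+r_k^2\Big)\qquad\text{and}\qquad\big|\hat\Lambda-\|\mu\|\big|\le Cr_k .
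$$
\end{corollary}

Suppose that a number $\bar r\ge r_k$ is known, and reject $\mu=0$ when $\hat\Lambda>C\bar r$, with $C$ from the corollary. This test has type I error at most $e^{-k}$. Its type II error is at most $e^{-k}$ whenever $\|\mu\|>2C\bar r$.

\subsection{Linear regression}

Let $(W_i,Y_i)$, $i\le n$, be i.i.d.\ with $Y_i=\langle W_i,\beta\rangle+\xi_i$. Assume that
\begin{equation}\label{reg}
\esp W_1W_1^T=I_p,\quad \sup_{\|u\|=1}\esp\langle W_1,u\rangle^4\le L,\quad \esp(\xi_1|W_1)=0,\quad \esp(\xi_1^2|W_1)\le\sigma^2 .
\end{equation}
Let $\tilde\beta$ be a preliminary estimator based on independent data, possibly $\tilde\beta=0$. Put
$$
X_i=\tilde\beta+W_i(Y_i-\langle W_i,\tilde\beta\rangle).
$$
The estimator of $\|\beta\|^2$ proposed in \cite{CCCTW} for the dense case is the ordinary $U$-statistic of these vectors. We apply $\hat Q$ and $\hat\Lambda$ to them instead.

\begin{corollary}\label{cor:reg}
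Assume \eqref{reg}, let $1\le k\le n/(2\kappa')$, and set $\tau^2=\sigma^2+L\|\tilde\beta-\beta\|^2$. With probability at least $1-e^{-k}$,
$$
\big|\hat Q-\|\beta\|^2\big|\le C\Big(\tau\|\beta\|\sqrt{\frac kn}+\tau^2\,\frac{\sqrt{pk}+k}{n}\Big),\qquad
\big|\hat\Lambda-\|\beta\|\big|\le C\tau\Big(\frac{\sqrt{pk}+k}{n}\Big)^{1/2}.
$$
\end{corollary}

Neither $\sigma$ nor $L$ is used by the estimators. When $L=O(1)$ and $\|\tilde\beta-\beta\|\le\sigma$, this is the dependence on $k$ obtained in \cite[Theorem 4]{CCCTW}. It now holds without sub-Gaussian assumptions and for $k$ up to order $n$.

\section{Lower bounds}

Let $\mathcal X=(\RR^d)^m$ and $P=\mathcal N(\mu,I)$. Let $f:(\RR^d)^m\to\RR$ be affine in each of its $m$ arguments, and take $h(x_1,\dots,x_m)=f(x_1^{(1)},\dots,x_m^{(m)})$, where $x^{(j)}\in\RR^d$ is the $j$th component of $x$. Then $\theta=f(\mu)$. Write $\phi_k(\mu)$ for the rate \eqref{phi} in this model. Infima below are over all estimators or all tests.

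\begin{theorem}\label{th:low1}
For every such $f$, every $\mu^0$, every $n$ and every $k\ge8m$,
$$
\inf_{\hat T}\ \sup_{\mu:\ \phi_k(\mu)\le C\phi_k(\mu^0)}\prob_\mu\big(|\hat T-f(\mu)|\ge c\,\phi_k(\mu^0)\big)>e^{-k}.
$$
\end{theorem}

On this parameter set, the estimator of Theorem~\ref{th:main} has error $C'\phi_k(\mu^0)$. Thus no term of \eqref{phi} can be improved in general. For completeness, we also record the standard Gaussian bound for the norm.

\begin{theorem}\label{th:low2}
Let $P=\mathcal N(\mu,\Sigma)$ on $\RR^d$ with known $\Sigma\ne0$. Let $k\ge2$ and
$$
r^2=n^{-1}\max\big(\sqrt k\,\|\Sigma\|_F,\ k\|\Sigma\|_\op/2\big).
$$
Every test $\Delta$ satisfies
$$
\max\Big(\prob_0(\Delta=1),\ \sup_{\|\mu\|=r}\prob_\mu(\Delta=0)\Big)>e^{-k}.
$$
Consequently, no estimator of $\|\mu\|$ has error less than $r/2$ with probability at least $1-e^{-k}$ for all $\mu$.
\end{theorem}

\section{Proofs for Sections \ref{sec:generic} and \ref{sec:any}}

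\subsection{Preliminary lemmas}

\begin{lemma}\label{lem:N}
If $k\ell\ge cn$, then $N\le C\phi_k$.
\end{lemma}
\begin{proof}
Let $J$ map a centered function $g\in L_2(P)$ to the function $\ell^{-1}\sum_{i\le\ell}g(z_i)$ in $L_2(\nu)$. Its operator norm is at most $\ell^{-1/2}$. We have $H=\sum_{A\ne\emptyset}H_A$, where $H_A=J^{\otimes A}h_A$.

Fix $\cI\in\cP([m])$ and functions $u_B$, $B\in\cI$, of norm at most one. Let $\cI'\in\cP(A)$ consist of the nonempty sets $B\cap A$. In $\int H_A\prod_Bu_B$, first integrate out the variables outside $A$, and then move $J$ onto the test functions by taking adjoints. The function attached to $B\cap A$ then has norm at most $\ell^{-|B\cap A|/2}$. Hence
$$
\|H_A\|_\cI\le\ell^{-|A|/2}\|h_A\|_{\cI'} .
$$
At most $m-|A|$ cells of $\cI$ miss $A$, so $|\cI|-m\le|\cI'|-|A|$. Therefore
$$
k^{(|\cI|-m)/2}\|H_A\|_\cI\le k^{|\cI'|/2}(k\ell)^{-|A|/2}\|h_A\|_{\cI'},
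$$
and it remains to sum over $A$.
\end{proof}

The next lemma lets us work on a finite space.

\begin{lemma}\label{lem:finite}
There is a function $H'$, measurable with respect to a product of finite partitions, such that $N_k(H')\le2N$ and, with probability at least $1-e^{-k}/2$,
$$
\max_{b_1,\dots,b_m}\big|(H-H')(Z_{1,b_1},\dots,Z_{m,b_m})\big|\le N .
$$
\end{lemma}
\begin{proof}
If $N=0$, take $H'=0$. Otherwise, such functions are dense in $L_2(\nu^m)$, so we can choose one with
$$
\|H-H'\|_2^2\le N^2e^{-k}\Big/\Big(2\prod_jk_j\Big).
$$
Every partition norm is at most the $L_2$-norm, which gives the first claim. Chebyshev's inequality and a union bound give the second.
\end{proof}

We will use two classical facts.

First, $K$ real polynomials of degree at most $s$ in $D\le K$ variables have at most $(8esK/D)^D$ sign patterns \cite{War,Alon}.

Second, suppose that a class of sets cuts out at most $\mathcal S$ different subsets from any $K$ points. Then the empirical measure of $K$ i.i.d.\ points is within $\varepsilon$ of the true measure, uniformly over the class, except with probability at most $8\mathcal Se^{-K\varepsilon^2/32}$ \cite[Theorem 12.5]{DGL}.

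\begin{lemma}\label{lem:count}
For $\alpha\in(0,1)$ and $\lambda\ge1$, there exist $\kappa_0,C_0$ depending only on $m,\alpha,\lambda$ with the following property.

Let $k,D\ge1$ and $K\ge\kappa_0\max(k,D)$. Let $Z_1,\dots,Z_K$ be i.i.d.\ with law $\nu$ on a finite set, and let $E_1,\dots,E_t$ be Euclidean spaces, $0\le t\le m$. Let $g(y,z,v)$ be a polynomial of degree at most $m$ in $y\in\RR^D$ that is linear in each component of $v=(v_1,\dots,v_t)\in\prod_iE_i$. With $G$ standard Gaussian in $\prod_iE_i$, define
$$
S^2(y,u)=\esp\int g^2\big(y,z,u+G/\sqrt k\big)\,\nu(dz).
$$
Then, with probability at least $1-e^{-\lambda k}$,
$$
\#\big\{b\le K:\ |g(y,Z_b,u)|>C_0S(y,u)\big\}\le\alpha K
$$
simultaneously for all $y\in\RR^D$ and all $u$ with $\|u_i\|\le1$, $i\le t$.
\end{lemma}

\begin{proof}
Set $\varepsilon=2^{-m-2}\alpha$, $C_0=1/\varepsilon$ and $\lambda'=2\lambda+2m+4\log(1/\varepsilon)$.

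\emph{A fixed direction.} Fix $v$ and consider the sets
$$
U_{y,v}=\big\{z:\ g^2(y,z,v)>\varepsilon^{-1}\|g(y,\cdot,v)\|_2^2\big\},\qquad y\in\RR^D .
$$
Each has $\nu$-measure at most $\varepsilon$. For a given $z$, membership in $U_{y,v}$ is decided by the sign of a polynomial of degree at most $2m$ in $y$. Let $\mathcal B$ be the random set of those $v$ for which some $U_{y,v}$ contains more than $2\varepsilon K$ sample points. For each sample this set is semialgebraic, hence Borel. By the two facts above,
$$
\prob(v\in\mathcal B)\le8(16emK/D)^De^{-K\varepsilon^2/32}\le e^{-\lambda'k}
$$
once $\kappa_0$ is large enough. The last step uses $x^{-1}\log(16emx)\to0$ as $x=K/D\to\infty$.

\emph{Smoothed directions.} Let $\gamma_u$ be the law of $u+G/\sqrt k$. By Fubini's theorem and Markov's inequality, $\gamma_0(\mathcal B)\le e^{-\lambda'k/2}$ except with probability $e^{-\lambda'k/2}\le e^{-\lambda k}$. We work on this event. If all $\|u_i\|\le1$, then
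$$
\int(d\gamma_u/d\gamma_0)^2d\gamma_0=\exp\Big(k\sum_i\|u_i\|^2\Big)\le e^{mk}.
$$
The Cauchy--Schwarz inequality gives $\gamma_u(\mathcal B)\le(e^{mk}\gamma_0(\mathcal B))^{1/2}\le\varepsilon$ for all such $u$.

Fix $y$ and $u$, write $S=S(y,u)$, and draw $v\sim\gamma_u$. By Markov's inequality, $\|g(y,\cdot,v)\|_2^2\le S^2/\varepsilon$ with probability at least $1-\varepsilon$. If this holds and $v\notin\mathcal B$, then $|g(y,Z_b,v)|>S/\varepsilon$ for at most $2\varepsilon K$ indices. Thus
\begin{equation}\label{smooth}
\int\#\big\{b:|g(y,Z_b,v)|>S/\varepsilon\big\}\,\gamma_u(dv)\le4\varepsilon K=2^{-m}\alpha K .
\end{equation}

\emph{Removing the smoothing.} By multilinearity, the average of $g(y,z,u+G/\sqrt k)$ over the $2^t$ changes of sign $G_i\to\pm G_i$ equals $g(y,z,u)$. At least one of these $2^t$ values has modulus at least $|g(y,z,u)|$, and they all have the same law. Hence every index $b$ with $|g(y,Z_b,u)|>S/\varepsilon$ contributes at least $2^{-m}$ to the left side of \eqref{smooth}. There are therefore at most $\alpha K$ such indices.
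\end{proof}

\subsection{Proof of Proposition \ref{prop:core}}

If $N=0$, then all entries of $M$ equal $\theta$ almost surely, and $F=0$ works. Assume $N>0$. By Lemma~\ref{lem:finite}, we may replace $H$ by $H'$, at the cost of an error $N$ and a probability $e^{-k}/2$. We identify points in the same cell of the finite partitions and discard null cells. From now on all spaces are finite, and we write $H$ for $H'$, so that $N_k(H)\le2N$.

For $0\le r\le m$, average over the first $r$ arguments:
$$
H_r^w(z_{r+1},\dots,z_m)=\sum_{b_1,\dots,b_r}\Big(\prod_{j\le r}\bar w_{j,b_j}\Big)H(Z_{1,b_1},\dots,Z_{r,b_r},z_{r+1},\dots,z_m).
$$
Then $H_0^w=H$, and $H_m^w$ is the number that we have to bound.

\paragraph{Step 1: conditional second moments.}
Fix $r\in[m]$ and a partition $\cI$ of $\{r+1,\dots,m\}$, which is empty if $r=m$. Let $u=(u_B)_{B\in\cI}$, where $u_B$ is a function of $z_B$. For $\cJ\subseteq\cI$, set
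$$
B_\cJ=\{r\}\cup\bigcup_{B\in\cJ}B,\qquad
f_\cJ^{w,u}=\int H_{r-1}^w\prod_{B\in\cI\setminus\cJ}u_B .
$$
The integral is over the variables in the cells of $\cI\setminus\cJ$, so $f_\cJ^{w,u}$ is a function of $z_{B_\cJ}$. In particular, $f_\emptyset^{w,u}$ is a function of $z_r$, and
\begin{equation}\label{avg}
\int H_r^w\prod_{B\in\cI}u_B=\sum_b\bar w_{r,b}\,f_\emptyset^{w,u}(Z_{r,b}).
\end{equation}

Condition on the groups $Z_{j,b}$ with $j<r$. The value $f_\emptyset^{w,u}(z_r)$ is linear in each $u_B$. It is also a polynomial of degree at most $r-1$ in $y=(\bar w_{j,b})_{j<r}$, with a dummy variable if $r=1$. The number of variables is $D\le2k_r/\kappa$. We apply Lemma~\ref{lem:count} to the groups $Z_{r,b}$, with the $L_2$ spaces of the cells of $\cI$ as Euclidean spaces, and with
$$
K=k_r,\qquad\alpha=2^{-m^2-3},\qquad\lambda=1+\log(2m^{m+1}).
$$
This is allowed if $\kappa\ge\max(8,2\kappa_0)$, which fixes $\kappa$.

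To compute $S$, expand $\prod_B(u_B+G_B/\sqrt k)$. The terms are uncorrelated, and a standard Gaussian $G_B$ satisfies $\esp\langle a,G_B\rangle^2=\|a\|_2^2$. We get
\begin{equation}\label{S}
S^2(w,u)=\sum_{\cJ\subseteq\cI}k^{-|\cJ|}\,\|f_\cJ^{w,u}\|_2^2 .
\end{equation}
There are at most $m^{m+1}$ pairs $(r,\cI)$. Hence, with probability at least $1-e^{-k}/2$,
\begin{equation}\label{count}
\#\big\{b:\ |f_\emptyset^{w,u}(Z_{r,b})|>C_0S(w,u)\big\}\le\alpha k_r
\end{equation}
for all $r$, all $\cI$, all $w\in\cW$ and all $u$ with $\|u_B\|_2\le1$. The rest of the proof is deterministic on this event. In particular, $u$ may depend on $w$ and on all the data.

\paragraph{Step 2: a finite tree of directions.}
A node of level $r$ is a triple $\nn=(r,\cI,u)$. Here $\cI$ is a partition of $\{r+1,\dots,m\}$, and $w\mapsto u(w)=(u_B(w))_{B\in\cI}$ is continuous on $\cW$ with $\|u_B(w)\|_2\le1$. The value of the node is
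$$
V_\nn(w)=k^{(|\cI|-m+r)/2}\,\Big|\int H_r^w\prod_{B\in\cI}u_B(w)\Big| .
$$
The root has level $m$ and the empty partition, so its value is $|H_m^w|$. Nodes of level $0$ are leaves. By \eqref{N}, their values are at most $2N$.

A node of level $r\ge1$ has one child $\nn_\cJ$ of level $r-1$ for each $\cJ\subseteq\cI$. The partition of this child is $(\cI\setminus\cJ)\cup\{B_\cJ\}$. It keeps the functions $u_B$ for $B\in\cI\setminus\cJ$, and on the new cell it uses
$$
u_{B_\cJ}(w)=\frac{f_\cJ}{\max(\|f_\cJ\|_2,N)},\qquad\text{where }f_\cJ=f_\cJ^{w,u(w)} .
$$
This function is continuous in $w$ and has norm at most one. The child has $|\cI|-|\cJ|+1$ cells, so
\begin{equation}\label{child}
V_{\nn_\cJ}(w)=k^{(|\cI|-|\cJ|-m+r)/2}\,\frac{\|f_\cJ\|_2^2}{\max(\|f_\cJ\|_2,N)}
\ \ge\ k^{(|\cI|-|\cJ|-m+r)/2}\,\|f_\cJ\|_2-N .
\end{equation}
Here we used $|\cI|\le m-r$, which makes the power of $k$ at most one. Each node has at most $2^m$ children, so each level has at most $2^{m^2}$ nodes.

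\paragraph{Step 3: the trimming rule.}
Let $\psi(x)=\min(1,(x-1)_+)$. For $r\in[m]$, define
$$
F_{r,b}(w)=\max_{\nn=(r,\cI,u)}\ \psi\bigg(\frac{|f_\emptyset^{w,u(w)}(Z_{r,b})|}{C_0S(w,u(w))+N}\bigg),
$$
where the maximum is over the nodes of level $r$ in the tree. This map is continuous. By \eqref{count}, each node gives a nonzero value to at most $\alpha k_r$ indices. Therefore
$$
\sum_bF_{r,b}(w)\le2^{m^2}\alpha k_r=k_r/8 .
$$

Suppose that $w$ obeys $F$, and let $\nn$ be a node of level $r\ge1$. If $w_{r,b}>0$, then $F_{r,b}(w)<1$, and so $|f_\emptyset(Z_{r,b})|<2(C_0S+N)$ at this node. Combining \eqref{avg}, \eqref{S} and \eqref{child}, we obtain
\begin{align*}
V_\nn(w)&\le2N+2C_0\sum_{\cJ\subseteq\cI}k^{(|\cI|-|\cJ|-m+r)/2}\,\|f_\cJ\|_2\\
&\le2N+2C_0\sum_{\cJ\subseteq\cI}\big(V_{\nn_\cJ}(w)+N\big).
\end{align*}
Applying this inequality $m$ times, from the leaves to the root, gives $|H_m^w|\le CN$. \qed

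\subsection{Proof of Theorem \ref{th:main}}

Work on the event of Proposition~\ref{prop:core}, and let $F$ be the rule given there. Consider a $k$-corruption of the sample, with array $M'$. Put $F^*_{j,b}=1$ if the group $T_{j,b}$ contains a changed observation, and $F^*_{j,b}=F_{j,b}$ otherwise. Since $k\le k_j/8$, the map $F^*$ is a trimming rule.

If $w$ obeys $F^*$, then it obeys $F$ and gives zero weight to all changed groups. Hence $|M'(w)-\theta|=|M(w)-\theta|\le CN$. Lemma~\ref{lem:fix}, applied to $M'$, gives $|\hat\theta-\theta|\le CN$. Finally, $k\ell\ge n/(2m\kappa^m)$, so $N\le C\phi_k$ by Lemma~\ref{lem:N}. \qed

\subsection{Proof of Corollary \ref{cor:poly}}

Let $h$ be the symmetric function, affine in each of its $m$ arguments, for which $h(x,\dots,x)=f(x)$. It satisfies Condition $(H)$, and $\theta=f(\mu)$. For $|A|=r$,
$$
h_A=\frac{(m-r)!}{m!}\,D^rf(\mu)\big[(x_j-\mu)_{j\in A}\big].
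$$
Write $X_1-\mu=\Sigma^{1/2}\zeta$ with $\esp\zeta\zeta^T\preceq I$. The map $v\mapsto\langle v,\zeta\rangle$ is a contraction into $L_2(P)$. Taking adjoints as in Lemma~\ref{lem:N}, we bound each partition norm of $h_A$ by the corresponding norm of the tensor in the statement. Now apply Theorem~\ref{th:main}. \qed

\section{Proofs for Section \ref{sec:two}}

\subsection{A preliminary lemma}

\begin{lemma}\label{lem:stab}
Let $Y_1,\dots,Y_K$ be i.i.d.\ vectors taking finitely many values in a Euclidean space, and let $\Gamma=\esp Y_1Y_1^T$. If $K/k$ exceeds an absolute constant, then with probability at least $1-e^{-k}/4$ there is $I\subseteq[K]$ with $|I^c|\le K/80$ such that
$$
\max_{b\in I}\|Y_b\|^2\le C\,\tr\Gamma,\qquad\Big\|\sum_{b\in I}Y_bY_b^T\Big\|_\op\le CK\big(\|\Gamma\|_\op+k^{-1}\tr\Gamma\big).
$$
\end{lemma}
\begin{proof}
Set $s^2=\|\Gamma\|_\op+k^{-1}\tr\Gamma$. Use Lemma~\ref{lem:count} with $\alpha=1/720$ and $\lambda=4$, once for $g=\|z\|$ and once for $g=\langle z,v\rangle$. With probability at least $1-2e^{-4k}\ge1-e^{-k}/4$, two properties hold. At most $\alpha K$ indices have $\|Y_b\|^2>C_0^2\,\tr\Gamma$. For each $u$ with $\|u\|\le1$, at most $\alpha K$ indices have $|\langle Y_b,u\rangle|>C_0s$.

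Let $U$ be positive semidefinite with trace one, and draw $\zeta\sim\mathcal N(0,U)$. Since $\prob(\|\zeta\|^2>1/\alpha)\le\alpha$, the expected number of $b$ with $|\langle Y_b,\zeta\rangle|>C_0s/\sqrt\alpha$ is at most $2\alpha K$. An index with $Y_b^TUY_b>4C_0^2s^2/\alpha$ is counted with probability greater than $1/2$. So there are at most $4\alpha K$ such indices.

Thus, for each $U$, there is $w\in[0,1]^K$ with
$$
\sum_b(1-w_b)\le4\alpha K\qquad\text{and}\qquad\sum_bw_bY_b^TUY_b\le4C_0^2Ks^2/\alpha .
$$
The last sum is bilinear in $(w,U)$, and both range over convex compact sets. By the minimax theorem, one $w$ works for all $U$. Take for $I$ the set of $b$ with $w_b\ge1/2$ and $\|Y_b\|^2\le C_0^2\,\tr\Gamma$. Then $|I^c|\le9\alpha K=K/80$, and both bounds follow.
\end{proof}

\subsection{Proof of Theorem \ref{th:two}}

\paragraph{A good submatrix.}
Replace $H$ by the function $H'$ of Lemma~\ref{lem:finite}. Outside an event of probability $e^{-k}/2$, this changes the operator norm of any submatrix by at most $KN$.

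Apply Lemma~\ref{lem:stab} to $Y_a=H'(Z_{1,a},\cdot)\in L_2(\nu)$. Their second moment operator has norm $\|H'\|_{\{1\},\{2\}}^2\le4N^2$ and trace $\|H'\|_2^2\le4kN^2$. We obtain a set $I$ for which the Gram matrix $\Gamma'=(\langle Y_a,Y_{a'}\rangle)_{a,a'\in I}$ satisfies
$$
\|\Gamma'\|_\op\le CKN^2,\qquad\tr\Gamma'\le CKkN^2 .
$$
Conditionally on the groups $Z_{1,a}$, the columns $(H'(Z_{1,a},Z_{2,b}))_{a\in I}$, $b\in[K]$, are i.i.d.\ with second moment matrix $\Gamma'$. A second application of Lemma~\ref{lem:stab} gives a set $J$ of columns for which the submatrix has squared operator norm at most $CK^2N^2$. The total failure probability is at most $e^{-k}$.

Remove from $I$ and $J$ the groups containing a changed observation. If $\kappa'\ge40$, we are left with
\begin{equation}\label{good}
|I^c|+|J^c|\le K/20,\qquad\|(M-\theta\mathbf 1\mathbf 1^T)_{I\times J}\|_\op\le K\rho,\qquad\rho=CN .
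\end{equation}
From here on, $M$ is the matrix computed from the possibly corrupted sample. Let $\cG\subseteq[2K]$ be the set of indices of $\AA(q)$ that correspond to $I$ and $J$.

\paragraph{Upper bound on $R(q)$.}
Put $\tau=K(\rho+|q-\theta|)$. For every $w$, the restriction of $\AA_w(q)$ to $\cG\times\cG$ has norm at most $\tau$. Consider a step at which $\lambda=\|\AA_w(q)\|_\op>2\tau$. The rows of the eigenvector equation indexed by $\cG$ give
$$
\lambda\|v_\cG\|\le\tau\|v_\cG\|+\lambda\|v_{\cG^c}\| .
$$
Hence $\|v_{\cG^c}\|\ge\|v_\cG\|/2$, that is, $\|v_{\cG^c}\|^2\ge1/5$. At least one fifth of the weight removed at this step comes from $\cG^c$, whose initial weight is at most $K/20$. The first iterate with $\|\AA_w(q)\|_\op\le2\tau$ has therefore lost at most $K/4$ in total. Such an iterate exists because the procedure ends at $\AA_w(q)=0$. We conclude that
\begin{equation}\label{Rup}
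R(q)\le2K(\rho+|q-\theta|).
\end{equation}

\paragraph{Lower bound on $R(q)$.}
Let $w$ attain $R(q)$. Let $x\in\RR^{2K}$ have entries $\sqrt{w_i}$ on the indices corresponding to $I$, and zero elsewhere. Define $y$ in the same way for $J$. Then $\|x\|^2\ge0.7K$ and $\|y\|^2\ge0.7K$, and
$$
x^T\big(\AA_w(\theta)-\AA_w(q)\big)y=(q-\theta)\|x\|^2\|y\|^2 .
$$
Together with \eqref{good}, this yields
\begin{equation}\label{Rlow}
0.7K\,|q-\theta|\le R(q)+K\rho .
\end{equation}

\paragraph{Conclusion.}
By \eqref{good}, the average of the entries of $M_{I\times J}$ is within $2\rho$ of $\theta$, and each of these entries is within $K\rho$ of $\theta$. The grid joining the smallest and the largest entry has spacing at most $2\rho$. So some $q\in\mathcal Q$ satisfies $|q-\theta|\le3\rho$. Now \eqref{Rup} gives $R(\tilde\theta)\le8K\rho$, and \eqref{Rlow} gives $|\tilde\theta-\theta|\le13\rho$. Lemma~\ref{lem:N} completes the proof. \qed

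\subsection{Proofs of Corollaries \ref{cor:norm} and \ref{cor:reg}}

For $h=\langle x_1,x_2\rangle$, we have $h_{\{j\}}=\langle x_j-\mu,\mu\rangle$ and $h_{\{1,2\}}=\langle x_1-\mu,x_2-\mu\rangle$. The first has $L_2$-norm $\langle\mu,\Sigma\mu\rangle^{1/2}$. The two partition norms of the second are $\|\Sigma\|_F$ and $\|\Sigma\|_\op$. Theorem~\ref{th:two} gives the bound on $\hat Q$.

This bound implies $e:=|\hat Q_+-\|\mu\|^2|\le C(\|\mu\|r_k+r_k^2)$. If $\|\mu\|\le r_k$, use $|\hat\Lambda-\|\mu\||\le\sqrt e$. Otherwise, use $|\hat\Lambda-\|\mu\||\le e/\|\mu\|$. This proves Corollary~\ref{cor:norm}.

In the regression model, condition on $\tilde\beta$. The vectors $X_i$ are then i.i.d.\ with mean $\beta$. For a unit vector $u$, condition \eqref{reg} and the Cauchy--Schwarz inequality give
$$
{\rm Var}\,\langle X_1,u\rangle\le\esp\big[\langle W_1,u\rangle^2(\langle W_1,\beta-\tilde\beta\rangle+\xi_1)^2\big]\le\tau^2 .
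$$
Thus $\|\Sigma\|_\op\le\tau^2$ and $\|\Sigma\|_F\le\tau^2\sqrt p$, and Corollary~\ref{cor:reg} follows from Corollary~\ref{cor:norm}. \qed

\section{Proofs of the lower bounds}

\subsection{Proof of Theorem \ref{th:low1}}

We use the following form of Lata{\l}a's theorem \cite[Theorem 1.3]{AW}. If $G$ is a standard Gaussian vector, $g$ is a polynomial of degree at most $m$, and $s\ge2$, then
$$
\|g(G)-\esp g(G)\|_{L_s}\asymp\sum_{r=1}^m\sum_{\cI\in\cP([r])}s^{|\cI|/2}\,\|\esp D^rg(G)\|_\cI ,
$$
with constants depending only on $m$.

Since $f$ is multi-affine, $\esp D^rf(\mu+aG)=D^rf(\mu)$ for every $a$. This tensor consists of a bounded number of nonzero subarrays. Up to the order of the axes, they are the coefficient tensors of the components $h_A$ with $|A|=r$. The partition norms of $h_A$ equal those of its coefficient tensor. Also, a partition norm of the full tensor lies between the maximum and the sum of the norms of the subarrays. Therefore, for $t\in[1/2,2]$ and $s\ge2$,
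\begin{equation}\label{equiv}
\big\|f\big(\mu+\sqrt{t/n}\,G\big)-f(\mu)\big\|_{L_s}\asymp\phi_s(\mu).
\end{equation}
If $\phi_k(\mu^0)=0$, there is nothing to prove. Otherwise, use the prior $\mu=\mu^0+G/\sqrt n$.

\emph{The prior is concentrated on the parameter set.} Let $G'$ be an independent copy of $G$. Apply \eqref{equiv} first at $\mu$, and then at $\mu^0$ with $t=2$ and $t=1$. This gives
$$
\|\phi_k(\mu)\|_{L_k}\le C\,\big\|f\big(\mu^0+(G+G')/\sqrt n\big)-f\big(\mu^0+G/\sqrt n\big)\big\|_{L_k}\le C'\phi_k(\mu^0).
$$
By Markov's inequality,
\begin{equation}\label{prior}
\prob\big(\phi_k(\mu)>eC'\phi_k(\mu^0)\big)\le e^{-k}.
\end{equation}

\emph{The posterior is spread out.} Given the data, $\mu$ has law $\mathcal N(\bar\mu,I/(2n))$, where $\bar\mu=(\mu^0+\bar X)/2$. Let $\mu'$ be a conditionally independent copy of $\mu$. Write
$$
\mu=\bar\mu+G_1/\sqrt{2n},\qquad\mu'=\bar\mu+G_2/\sqrt{2n},\qquad\Xi=f(\mu)-f(\mu').
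$$
The vectors $\bar\mu,G_1,G_2$ are independent and Gaussian, and $\bar\mu$ has mean $\mu^0$ and independent coordinates. By multi-affinity,
$$
\esp(\Xi\,|\,G_1)=f\big(\mu^0+G_1/\sqrt{2n}\big)-f(\mu^0).
$$
Take $s=k/(4m)\ge2$. Jensen's inequality and \eqref{equiv} give $\|\Xi\|_{L_s}\ge c\phi_s(\mu^0)\ge c'\phi_k(\mu^0)$.

The variable $\Xi$ is a Gaussian polynomial of degree at most $m$, so $\|\Xi\|_{L_{2s}}\le3^{m/2}\|\Xi\|_{L_s}$ by hypercontractivity \cite[Chapter 5]{Jan}. The Paley--Zygmund inequality, applied to $|\Xi|^s$, yields
$$
\prob\big(|\Xi|\ge\|\Xi\|_{L_s}/2\big)\ge(1-2^{-s})^2\,3^{-ms}\ge\tfrac12\,3^{-k/4}.
$$
For any estimator $\hat T$, the pairs $(\hat T,\mu)$ and $(\hat T,\mu')$ have the same law. By the triangle inequality,
$$
\prob\big(|\hat T-f(\mu)|\ge c'\phi_k(\mu^0)/4\big)\ge\tfrac14\,3^{-k/4}>2e^{-k}.
$$
Subtracting the probability in \eqref{prior} proves the theorem. \qed

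\subsection{Proof of Theorem \ref{th:low2}}

Restricting to the range of $\Sigma$, we may assume that $\Sigma={\rm diag}(\lambda_i)$, with all $\lambda_i>0$ and $\lambda_1=\|\Sigma\|_\op$. For a prior on $\mu$ with mixture law $\bar\prob$,
$$
\int\frac{(d\bar\prob)^2}{d\prob_0}=\esp\exp\big(n\langle\mu,\Sigma^{-1}\mu'\rangle\big),
$$
where $\mu,\mu'$ are independent draws from the prior.

If $r^2=k\lambda_1/(2n)$, take the point mass at $re_1$. The integral then equals $e^{k/2}$. Otherwise, take $\mu_i=\pm\lambda_i\sqrt{t/n}$ with independent uniform signs and $t=\sqrt k/\|\Sigma\|_F$. Then $\|\mu\|=r$, and the integral equals $\prod_i\cosh(t\lambda_i)\le e^{k/2}$.

In both cases, if $\prob_0(\Delta=1)\le e^{-k}$, the Cauchy--Schwarz inequality gives
$$
\bar\prob(\Delta=1)\le e^{-k/4}<1-e^{-k}.
$$
This proves the claim for tests. The claim for estimators follows by thresholding at $r/2$. \qed

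{\small
\begin{thebibliography}{99}

\bibitem{AJKSZ} J.~Acharya, A.~Jain, G.~Kamath, A.~T. Suresh and H.~Zhang. Robust estimation for random graphs. In {\em Conference on Learning Theory}, 2022.

\bibitem{Ada} R.~Adamczak. Moment inequalities for $U$-statistics. {\em Ann. Probab.}, 34(6):2288--2314, 2006.

\bibitem{AW} R.~Adamczak and P.~Wolff. Concentration inequalities for non-Lipschitz functions with bounded derivatives of higher order. {\em Probab. Theory Related Fields}, 162:531--586, 2015.

\bibitem{AA} I.~Aden-Ali. On the injective norm of sums of random tensors and the moments of Gaussian chaoses. arXiv preprint, 2025.

\bibitem{Alon} N.~Alon. Tools from higher algebra. In {\em Handbook of Combinatorics}. Elsevier, 1995.

\bibitem{Bar} Y.~Baraud. Non-asymptotic minimax rates of testing in signal detection. {\em Bernoulli}, 8(5):577--606, 2002.

\bibitem{BF} G.~Blanchard and J.-B. Fermanian. Nonasymptotic one- and two-sample tests in high dimension with unknown covariance structure. In {\em Foundations of Modern Statistics}. Springer, 2023.

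\bibitem{CCCTW} A.~Carpentier, O.~Collier, L.~Comminges, A.~B. Tsybakov and Y.~Wang. Estimation of the $\ell_2$-norm and testing in sparse linear regression with unknown variance. arXiv preprint, October 2020.

\bibitem{Cat} O.~Catoni. Challenging the empirical mean and empirical variance: a deviation study. {\em Ann. Inst. H. Poincar\'e Probab. Statist.}, 48(4):1148--1185, 2012.

\bibitem{CG} O.~Catoni and I.~Giulini. Dimension-free PAC-Bayesian bounds for matrices, vectors, and linear least squares regression. arXiv preprint, 2017.

\bibitem{DL} J.~Depersin and G.~Lecu\'e. Robust sub-Gaussian estimation of a mean vector in nearly linear time. {\em Ann. Statist.}, 50(1):511--536, 2022.

\bibitem{DGL} L.~Devroye, L.~Gy\"orfi and G.~Lugosi. {\em A Probabilistic Theory of Pattern Recognition}. Springer, 1996.

\bibitem{DLLO} L.~Devroye, M.~Lerasle, G.~Lugosi and R.~I. Oliveira. Sub-Gaussian mean estimators. {\em Ann. Statist.}, 44(6):2695--2725, 2016.

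\bibitem{DGPP} I.~Diakonikolas, T.~Gouleakis, J.~Peebles and E.~Price. Sample-optimal identity testing with high probability. In {\em ICALP}, 2018.

\bibitem{DKP} I.~Diakonikolas, D.~M. Kane and A.~Pensia. Outlier robust mean estimation with subgaussian rates via stability. In {\em NeurIPS}, 2020.

\bibitem{GLZ} E.~Gin\'e, R.~Lata{\l}a and J.~Zinn. Exponential and moment inequalities for $U$-statistics. In {\em High Dimensional Probability II}. Birkh\"auser, 2000.

\bibitem{Hop} S.~B. Hopkins. Mean estimation with sub-Gaussian rates in polynomial time. {\em Ann. Statist.}, 48(2):1193--1213, 2020.

\bibitem{Jan} S.~Janson. {\em Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

\bibitem{JL} E.~Joly and G.~Lugosi. Robust estimation of $U$-statistics. {\em Stochastic Process. Appl.}, 126(12):3760--3773, 2016.

\bibitem{KV} W.~Kong and G.~Valiant. Estimating learnability in the sublinear data regime. arXiv:1805.01626, 2018.

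\bibitem{Lat} R.~Lata{\l}a. Estimates of moments and tails of Gaussian chaoses. {\em Ann. Probab.}, 34(6):2315--2331, 2006.

\bibitem{LM} G.~Lugosi and S.~Mendelson. Sub-Gaussian estimators of the mean of a random vector. {\em Ann. Statist.}, 47(2):783--794, 2019.

\bibitem{MW} S.~Minsker and X.~Wei. Robust modifications of $U$-statistics and applications to covariance estimation problems. {\em Bernoulli}, 26(1):694--727, 2020.

\bibitem{VG} N.~Verzelen and E.~Gassiat. Adaptive estimation of high-dimensional signal-to-noise ratios. {\em Bernoulli}, 24(4B):3683--3710, 2018.

\bibitem{War} H.~E. Warren. Lower bounds for approximation by nonlinear manifolds. {\em Trans. Amer. Math. Soc.}, 133:167--178, 1968.

\end{thebibliography}
}

\end{document}
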